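\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{A sharp Erd\H{o}s--Fuchs theorem for three or more summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11B34, 11K38, 11P21, 05D40}
\keywords{Erd\H{o}s--Fuchs theorem, Montgomery's Lemma, Representation functions, Exponential sums, Irregularities of Distribution.}

\begin{document}

\begin{abstract}
The Erd\H{o}s--Fuchs theorem says that the pairwise sums of a sequence of nonnegative integers cannot be spread too evenly. We find the optimal error term for $k\ge 3$ summands: if $R_k(n)$ is the number of solutions of $a_{i_1}+\dots+a_{i_k}\le n$ and $c>0$, then
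$$R_k(n)=cn+o\big(n^{(1-1/k)^2}\big)$$
is impossible, while the error $O(n^{(1-1/k)^2})$ is attained. More generally, we determine the optimal exponent for every $k\ge2$ and every main term $cn^\beta$ with $0<\beta<k$. The lower bound rests on Montgomery's Lemma with nonnegative weights. For two summands, our construction improves Ruzsa's error term $n^{1/4}\log n$ to $n^{1/4}\sqrt{\log n}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Erd\H{o}s--Fuchs theorem.}
The problem studied here grew out of the Gauss circle problem. Throughout, $0\le a_1\le a_2\le\cdots$ is a sequence of integers tending to infinity, and
$$R_k(n)=\#\{(i_1,\dots,i_k):\ a_{i_1}+\dots+a_{i_k}\le n\}.$$
If the $a_i$ are the squares, then $R_2(n)$ counts lattice points in a quarter of a disk, and the work of Hardy and Landau shows that it fluctuates by at least a multiple of $n^{1/4}$. Erd\H{o}s and Fuchs discovered that such fluctuations occur for every sequence.

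\begin{thm*}[Erd\H{o}s--Fuchs \cite{EF}; Jurkat, Montgomery--Vaughan \cite{MV}]
There is no sequence $(a_i)$ and no $c>0$ for which
\begin{equation}\label{e.EF}
R_2(n)=cn+o(n^{1/4}).
\end{equation}
\end{thm*}

The original statement in \cite{EF} was weaker by a factor $\sqrt{\log n}$. The exponent in \eqref{e.EF} is the right one: Ruzsa \cite{Ru} constructed a sequence with
\begin{equation}\label{e.Ru}
R_2(n)=cn+O(n^{1/4}\log n).
\end{equation}

\subsection{Related results.}
Vaughan \cite{Va} took up the problem for $k$ summands and main terms $cn^\beta$. Up to powers of $\log n$, he obtained lower bounds for the error with exponents
\begin{equation}\label{e.Va}
\frac\beta2-\frac14\quad\text{for }\ \frac12<\beta\le\frac k2,
\qquad\qquad
\frac\beta2\Big(1-\frac1k\Big)\quad\text{for }\ \frac k2\le\beta<k.
\end{equation}
Hayashi \cite{Ha2} removed the logarithm for $\beta<k/2$ and found further bounds for $\beta<1$ in \cite{Ha1}. A general bound with the second exponent in \eqref{e.Va} is also attributed to him, see \cite{DP}. Extensions to sums of $k$ different sequences, with the exponent $1/4$, are due to Horv\'ath \cite{Ho}, Tang \cite{Ta}, and Chen and Tang \cite{CT}.

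In the opposite direction, Dai and Pan \cite{DP} extended Ruzsa's construction to all $k$ and $\beta$. For $k\ge3$ and $\beta=1$ their error term is $O(n^{1-1/k-1/k^2}\sqrt{\log n})$. They also discuss a question going back to Vaughan: can the error be $o(n^{\beta-3\beta/(2k)})$? For a linear main term and $k\ge3$, all lower bounds known to us have exponent below $1/2$, and all of these upper bounds have exponent above $1/2$.

\subsection{Montgomery's Lemma with weights.}
Our approach comes from irregularities of distribution. Montgomery's Lemma \cite{Mo} gives a lower bound for the low-frequency part of a sum of Dirac masses. Bilyk, Dai and Steinerberger \cite{BDS} extended it to the Laplacian eigenfunctions $\phi_l$ of a compact $d$-dimensional manifold and to arbitrary weights $w_i\ge0$:
\begin{equation}\label{e.BDS}
\sum_{l=0}^X\Big|\sum_i w_i\phi_l(x_i)\Big|^2\gtrsim\frac{X}{(\log X)^{d/2}}\sum_i w_i^2 .
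\end{equation}
The logarithm was later removed in \cite{BGG}. The idea is to compare the spectral sum with a nonnegative kernel and to keep only the diagonal. As observed in \cite{BDS}, the estimate gives more than the constant eigenfunction only after $X$ has passed the effective number of points, $(\sum w_i)^2/\sum w_i^2$.

We use this argument on the line, exactly at that threshold, with weights which single out the terms $a_i$ of a given size. In one dimension the inequality is classical, and a form of it already appears in \cite{EF}. Our weights come from differentiating the generating function $f$, as in \cite{MV}. The new step is an estimate for $f'$ in terms of $f^k$ (Lemma \ref{l.root}). It gains a factor $f^{k-1}$, which is large at low frequencies, and it survives the possible zeros of $f$.

\section{Main results}\label{s.main}

We determine the optimal exponent in Vaughan's problem for all values of the parameters, and the exact order of the error when $\beta<k/2$. From now on $k\ge2$, $0<\beta<k$ and $c>0$ are fixed, implied constants may depend on them, and
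\begin{equation}\label{e.theta}
\gamma=\frac\beta k,\qquad\qquad \theta=(k-1)\,\gamma\,\max\Big\{1-\gamma,\ \frac12\Big\}.
\end{equation}

\subsection{A lower bound for all sequences.}
Our first result holds in mean square.

\begin{theorem}\label{t.lower}
For every sequence $(a_i)$,
$$\limsup_{N\to\infty}\ \frac1{N^{1+2\theta}}\sum_{n\le N}\big(R_k(n)-cn^\beta\big)^2>0 .$$
In particular, $R_k(n)=cn^\beta+o(n^\theta)$ is impossible.
\end{theorem}

For $\beta<k/2$, the number $\theta$ is strictly larger than both expressions in \eqref{e.Va}. For $\beta\ge k/2$ it is Vaughan's exponent, obtained here with no logarithmic loss.

The following heuristic explains the new exponent. Consecutive terms near $n$ are about $L=n^{1-\gamma}$ apart. Each term $a$ adds roughly a multiple of $(x-a)_+^{(k-1)\gamma}$ to $R_k(x)$. Before the next term arrives, this singular contribution has grown to $L^{(k-1)\gamma}$. For perfect powers the same exponent is known to arise from the flat points of $|x_1|^q+\dots+|x_k|^q= n$, see Randol \cite{Ra} and Kr\"atzel \cite{Kr}. Theorem \ref{t.lower} shows that no choice of the sequence removes this effect.

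\subsection{A matching construction.}

\begin{theorem}\label{t.upper}
There is a strictly increasing sequence $(a_i)$ such that
$$R_k(n)=cn^\beta+\begin{cases}O(n^\theta)&\text{if }\beta<k/2,\\[2pt] O\big(n^\theta(\log n)^{(k-1)/2}\big)&\text{if }\beta\ge k/2.\end{cases}$$
\end{theorem}

As in \cite{Ru,DP}, the sequence is random. However, its terms are not independent. We choose them in blocks of bounded cardinality, and each block cancels several moments of the rounding error made in the preceding one. Feedback of this kind is the principle behind higher-order sigma-delta quantization \cite{DD,Gu}.

\subsection{Linear main terms.}
The case $\beta=1$ is the original setting of Erd\H{o}s and Fuchs. For $k\ge3$ it lies in the range $\beta<k/2$, where $\theta=(1-1/k)^2$ and Theorems \ref{t.lower} and \ref{t.upper} match exactly.

\begin{theorem}\label{t.linear}
Let $k\ge3$ and $c>0$. No sequence satisfies $R_k(n)=cn+o(n^{(1-1/k)^2})$, and some strictly increasing sequence satisfies
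$$R_k(n)=cn+O\big(n^{(1-1/k)^2}\big).$$
\end{theorem}

Thus the exponent $1/4$ for two summands is followed by $4/9$, $9/16$, $16/25$, and so on. Two summands and Vaughan's question are treated in \S\ref{s.cor}.

\section{The lower bound via Montgomery's Lemma:\\ proof of Theorem \ref{t.lower}}

We begin with the analogue of \eqref{e.BDS} on the line.

\begin{lem}\label{l.mont}
If $x_i\in\mathbb R$, the weights $w_i\ge0$ are summable, and $T>0$, then
$$\int_{-T}^T\Big|\sum_i w_ie^{-\mathrm{i}tx_i}\Big|^2dt\ \ge\ T\sum_i w_i^2 .$$
\end{lem}

\begin{proof}
Inserting the factor $1-|t|/T$ does not increase the integral, and turns it into
$$T\sum_{i,j}w_iw_j\left(\frac{\sin (T(x_i-x_j)/2)}{T(x_i-x_j)/2}\right)^2 .$$
Every term is nonnegative, and the terms with $i=j$ give the claim.
\end{proof}

The next lemma controls the derivative of a holomorphic $k$-th root.

\begin{lem}\label{l.root}
Let $f,g,h$ be holomorphic near the closed disk with center $s$ and radius $\rho$. Suppose that on this disk $f^k=g+h$ and $0<G\le|g|\le\Lambda G$, and let $\eta$ be the maximum of $|h|$ there. Then
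$$|f'(s)|\lesssim_{\Lambda} G^{\frac1k-1}|g'(s)|+\frac1\rho\min\big\{G^{\frac1k-1}\eta,\ \eta^{\frac1k}\big\}.$$
\end{lem}

\begin{proof}
Suppose first that $\eta\le G/2$. Then the minimum equals its first entry and $|f(s)|^k\ge G/2$. The claim follows from $kf^{k-1}f'=g'+h'$ and Cauchy's estimate $|h'(s)|\le\eta/\rho$.

If $\eta>G/2$, then $|f|^k\le(2\Lambda+1)\eta$ on the disk, and Cauchy's estimate gives $|f'(s)|\lesssim_\Lambda\eta^{1/k}/\rho$. In this case $\eta^{1/k}\le2G^{1/k-1}\eta$, so the claim follows again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.lower}]
Put $E(n)=R_k(n)-cn^\beta$ and assume that $\sum_{n\le N}E(n)^2=o(N^{1+2\theta})$. By partial summation,
\begin{equation}\label{e.W}
W(\sigma):=\sum_{n\ge0}E(n)^2e^{-2\sigma n}=o(\sigma^{-1-2\theta})\qquad\text{as }\sigma\to0^+ .
\end{equation}
Under our assumption $R_k$ grows at most polynomially, and $\#\{i:a_i\le n\}^k\le R_k(kn)$. Hence $f(s)=\sum_ie^{-a_is}$ is holomorphic for $\operatorname{Re}s>0$. There we have $f^k=g+h$, where
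$$g(s)=c\,(1-e^{-s})\sum_{n\ge0}n^\beta e^{-ns},\qquad h(s)=(1-e^{-s})\sum_{n\ge0}E(n)e^{-ns}.$$
Poisson summation gives $\sum_{n\ge0} n^\beta e^{-ns}=\Gamma(\beta+1)\sum_{l\in\ZZ}(s+2\pi\mathrm{i}l)^{-\beta-1}$. The sum over $l\ne0$ and its derivative are bounded for $|s|\le1$. Therefore, as $s\to0$ in the right half-plane,
\begin{equation}\label{e.g}
g(s)=\big(c\,\Gamma(\beta+1)+o(1)\big)s^{-\beta},\qquad |g'(s)|\lesssim|s|^{-\beta-1}.
\end{equation}

Fix $K\ge1$ and set
$$T=K\sigma^{1-\gamma},\qquad\qquad \mathcal I=\int_{-T}^T|f'(\sigma+\mathrm{i}t)|^2\,dt .$$
We let $\sigma\to0$, so that $\sigma\le T$ and $T\to0$, and estimate $\mathcal I$ from both sides. The constants implied by $\lesssim$ will not depend on $K$, although the $o(\cdot)$ terms may.

\smallskip
\emph{The estimate from below.} By Cauchy--Schwarz and \eqref{e.W},
$$|h(\sigma)|\lesssim\sigma^{1/2}\,W(\sigma/2)^{1/2}=o(\sigma^{-\theta}).$$
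Since $\theta<\beta$, it follows from \eqref{e.g} that $\sigma^\gamma f(\sigma)\to(c\,\Gamma(\beta+1))^{1/k}$. Choose the weights $w_i=a_ie^{-\sigma a_i}$. The inequality $x\ge1-e^{-x}$ gives
$$\sigma^2\sum_iw_i^2\ \ge\ \sum_ie^{-2\sigma a_i}(1-e^{-\sigma a_i})^2=f(2\sigma)-2f(3\sigma)+f(4\sigma)\gtrsim\sigma^{-\gamma},$$
because $2^{-\gamma}-2\cdot3^{-\gamma}+4^{-\gamma}>0$ by strict convexity. As $f'(\sigma+\mathrm{i}t)=-\sum_iw_ie^{-\mathrm{i}ta_i}$, Lemma \ref{l.mont} yields
\begin{equation}\label{e.below}
\mathcal I\gtrsim T\sigma^{-2-\gamma}=K\sigma^{-1-2\gamma}.
\end{equation}

\smallskip
\emph{The estimate from above.} Let $s=\sigma+\mathrm{i}t$ with $|t|\le T$, and let $\eta(t)$ be the maximum of $|h(z)|$ over $|z-s|\le\sigma/4$. On this disk $\frac34|s|\le|z|\le\frac54|s|$. By \eqref{e.g}, Lemma \ref{l.root} applies with $G$ a fixed multiple of $|s|^{-\beta}$ and with $\Lambda\lesssim1$. Since $|s|\le2T$, we obtain
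\begin{equation}\label{e.point}
|f'(s)|\lesssim|s|^{-1-\gamma}+\sigma^{-1}\min\big\{T^{\beta-\gamma}\eta(t),\ \eta(t)^{1/k}\big\}.
\end{equation}
The square of the first term has integral $\lesssim\sigma^{-1-2\gamma}$ over $t\in\mathbb R$.

By subharmonicity, $\eta(t)^2$ is at most a constant times the mean of $|h|^2$ over the disk $|z-s|\le\sigma/2$. We integrate this bound in $t$, and then use $|1-e^{-z}|\le|z|$, Parseval's identity and \eqref{e.W}:
\begin{equation}\label{e.eta}
\begin{split}
\int_{-T}^T\eta(t)^2dt&\lesssim\frac1\sigma\int_{\sigma/2}^{3\sigma/2}\int_{-2T}^{2T}|h(x+\mathrm{i}y)|^2\,dy\,dx\\
&\lesssim T^2\,W(\sigma/2)=o(\sigma^{1-2\gamma-2\theta}).
\end{split}
\end{equation}
If $\gamma\le1/2$, then $\theta=(\beta-\gamma)(1-\gamma)$. Thus $T^{\beta-\gamma}=K^{\beta-\gamma}\sigma^\theta$, and
$$\int_{-T}^T\big(T^{\beta-\gamma}\eta(t)\big)^2dt=o(\sigma^{1-2\gamma}).$$
If $\gamma>1/2$, then $2\theta=\beta-\gamma$, and \eqref{e.eta} says that the mean of $\eta^2$ over $[-T,T]$ is $o(\sigma^{-\beta})$. By H\"older's inequality,
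$$\int_{-T}^T\eta(t)^{2/k}dt=T\cdot o(\sigma^{-\gamma})=o(\sigma^{1-2\gamma}).$$
In both cases the square of the second term in \eqref{e.point} has integral $o(\sigma^{-1-2\gamma})$. Hence $\mathcal I\lesssim(1+o(1))\,\sigma^{-1-2\gamma}$ with a constant independent of $K$. For large $K$ this contradicts \eqref{e.below}.
\end{proof}

\noindent\emph{Remark:} The main term entered only through \eqref{e.g}. Theorem \ref{t.lower} therefore remains true if finitely many terms $c_jn^{\beta_j}$ with $0<\beta_j<\beta$ are added to $cn^\beta$.

\section{Random rounding with feedback: proof of Theorem \ref{t.upper}}

In this section we work with real functions on $\ZZ$ that vanish on the negative integers, and intervals are intervals of integers. We write $u^{*r}$ for convolution powers, with $u^{*0}$ the unit mass at $0$, and $\nabla u(x)=u(x)-u(x-1)$.

For $\delta\in\mathbb R$, the Ces\`aro numbers are defined by $\sum_{n\ge0}A^\delta(n)z^n=(1-z)^{-\delta-1}$. They satisfy $\nabla A^\delta=A^{\delta-1}$ and $|A^\delta(n)|\lesssim_\delta(1+n)^\delta$, and convolution with $A^0$ produces partial sums. We say that $M$ has \emph{order} $b$ if it is a finite linear combination of functions $A^\delta$ with $\delta\le b$. In that case
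\begin{equation}\label{e.order}
|\nabla^qM(x)|\lesssim_{M,q}(1+x)^{b-q}\qquad\text{for all integers }x,q\ge0 .
\end{equation}

Fix $p=\lceil\beta\rceil+2$. A finitely supported function $u$ is \emph{balanced} if $\sum_xu(x)Q(x)=0$ for all polynomials $Q$ of degree less than $p$. Equivalently, $(1-z)^p$ divides $\sum_x u(x)z^x$. Positive convolution powers of a balanced function are balanced.

The first lemma moves the moments of an error into the next interval.

\begin{lem}\label{l.transfer}
Let $I$ be an interval and let $I'$ be an interval immediately to its right, with $|I'|\ge\max\{|I|,p\}$. There is a linear map $\Pi$ from functions supported in $I$ to functions supported in $I'$ such that $v-\Pi v$ is balanced and
$$\|\Pi v\|_\infty\le\frac{C_p}{|I'|}\,\max_x\Big|\sum_{t\le x}v(t)\Big|,$$
where $C_p$ depends only on $p$.
\end{lem}

\begin{proof}
Let $L=|I'|$ and let $V$ be the maximum on the right-hand side. For a polynomial $Q$ of degree less than $p$, let $\|Q\|$ be the maximum of $|Q|$ on the real convex hull of $I\cup I'$. We claim that
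\begin{equation}\label{e.norms}
L\|Q\|^2\lesssim_p\sum_{x\in I'}Q(x)^2\qquad\text{and}\qquad\Big|\sum_{x\in I}v(x)Q(x)\Big|\lesssim_pV\|Q\| .
\end{equation}
For the first bound, map $I'$ affinely onto $\{1/L,2/L,\dots,1\}$, which sends $I$ into $[-1,0]$. The quadratic forms $L^{-1}\sum_{x=1}^LQ(x/L)^2$ are positive definite for $L\ge p$ and converge to $\int_0^1Q^2$. So they are uniformly positive definite. The second bound follows by partial summation, since the variation of $Q$ on the convex hull is at most $2p\|Q\|$.

Let $Q_v$ be the unique polynomial of degree less than $p$ with $\sum_{I'}Q_vQ=\sum_IvQ$ for all such $Q$, and put $\Pi v=Q_v\one_{I'}$. Then $\Pi$ is linear and $v-\Pi v$ is balanced. Taking $Q=Q_v$ in \eqref{e.norms} gives $L\|Q_v\|^2\lesssim_pV\|Q_v\|$.
\end{proof}

Next, the effect of a balanced error is concentrated near its support.

\begin{lem}\label{l.local}
Let $M$ have order $b\in[0,\beta]$, and let $u$ be balanced and supported in $[y,y+L]$, where $L\ge1$. Then $u*M(x)=0$ for $x<y$, and
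$$|u*M(x)|\lesssim_M\|u\|_1\,L^b\Big(1+\frac{x-y}L\Big)^{-2}\qquad\text{for }x\ge y .$$
\end{lem}

\begin{proof}
Only the values of $M$ on $[x-y-L,\,x-y]$ enter. They vanish if $x<y$, and they are $O(L^b)$ if $0\le x-y\le2L$. If $x-y>2L$, then Newton's interpolation formula and \eqref{e.order} show that, on this interval, $M$ differs from a polynomial of degree less than $p$ by $O(L^p(x-y)^{b-p})$. The polynomial contributes nothing, and $p-b\ge2$.
\end{proof}

The last lemma gives square root cancellation in every convolution factor after the first. We use the maximal Azuma--Hoeffding inequality \cite{Hoe}: if $X_1,\dots,X_J$ are martingale differences with $|X_i|\le Y$, then
\begin{equation}\label{e.azuma}
\mathbb P\Big(\max_{j\le J}|X_1+\dots+X_j|>\tau Y\sqrt J\Big)\le2e^{-\tau^2/2}\qquad(\tau>0).
\end{equation}

\begin{lem}\label{l.chaos}
Let $n\ge3$, let $B,H>0$, and let $M$ be a deterministic function. Let $\nu_1,\dots,\nu_J$ be random functions adapted to a filtration $(\mathcal F_j)$, with $\EE[\nu_j(x)\,|\,\mathcal F_{j-1}]=0$ for all $x$. Assume that for every outcome $\|\nu_j\|_1\le B$ and
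\begin{equation}\label{e.H}
\sum_{j=1}^J\big|\nu_j^{*l}*M(x)\big|\le H\qquad(1\le l\le k,\ \ x\le n).
\end{equation}
Then, with probability at least $1-kn^{-2}$,
$$\big|(\nu_1+\dots+\nu_J)^{*r}*M(x)\big|\lesssim_{k,B}(J\log n)^{\frac{r-1}2}H\qquad(1\le r\le k,\ \ x\le n).$$
\end{lem}

\begin{proof}
Put $S_j=\nu_1+\dots+\nu_j$, $S_0=0$, $Z=\sqrt{J\log n}\ge1$, and
$$\Theta_r=\max_{j\le J}\ \max_{x\le n}|S_j^{*r}*M(x)|.$$
We show by induction that there are constants $K_q=K_q(B)$ such that, outside an event of probability at most $rn^{-2}$, we have $\Theta_q\le K_qZ^{q-1}H$ for all $1\le q\le r$. For $r=1$ this follows from \eqref{e.H}, with $K_1=1$.

For $r\ge2$, expand $(S_{i-1}+\nu_i)^{*r}-S_{i-1}^{*r}$ and sum over $i\le j$:
\begin{align*}
S_j^{*r}*M={}&r\sum_{i\le j}\nu_i*S_{i-1}^{*(r-1)}*M\\
&+\sum_{l=2}^{r-1}\binom rl\sum_{i\le j}\nu_i^{*l}*S_{i-1}^{*(r-l)}*M+\sum_{i\le j}\nu_i^{*r}*M .
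\end{align*}
We evaluate at $x\le n$, on the event where the bounds for $\Theta_1,\dots,\Theta_{r-1}$ hold. The last sum is at most $H$ in absolute value. Since $J\le Z^l$ for $l\ge2$, the inner sum in the middle is bounded by
$$JB^l\Theta_{r-l}\le B^lK_{r-l}Z^{r-1}H .$$
In the first sum, multiply the $i$-th term by the indicator of the $\mathcal F_{i-1}$-measurable event
$$\max_{y\le n}\big|S_{i-1}^{*(r-1)}*M(y)\big|\le K_{r-1}Z^{r-2}H .$$
This changes nothing on the event under consideration. On the whole probability space, the modified terms are martingale differences bounded by $Y=BK_{r-1}Z^{r-2}H$. Apply \eqref{e.azuma} with $\tau=3\sqrt{\log n}$ for each $x\in[0,n]$. Outside an event of probability $2(n+1)n^{-9/2}\le n^{-2}$, all their partial sums are bounded by $3BK_{r-1}Z^{r-1}H$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.upper}]
We first find a density with the right $k$-fold convolution, and then round it to the indicator function of a set.

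\smallskip
\emph{The density.} For $\delta>0$, the function $A^\delta(n)=\Gamma(n+\delta+1)/(\Gamma(\delta+1)\,n!)$ has an asymptotic expansion in the powers $n^\delta,n^{\delta-1},\dots$ with positive leading coefficient. Hence there are real numbers $c_l$, with $c_0>0$, such that
$$cn^\beta=\sum_{0\le l<\beta}c_lA^{\beta-l}(n)+O(1).$$
Choose a real polynomial $P$ with $P(0)>0$ and $P(w)^k=\sum_{l<\beta} c_lw^l+O(w^{\lceil\beta\rceil})$ as $w\to0$. Let $m_0$ have generating function $(1-z)^{-\gamma}P(1-z)$. Then $m_0(n)=(\kappa+o(1))\,n^{\gamma-1}$ with $\kappa=P(0)/\Gamma(\gamma)>0$.

Set $D=\max\{p,8C_p/\kappa\}$. Choose an integer $n_1\ge1$ such that, for all $n\ge n_1$,
$$\tfrac12\kappa n^{\gamma-1}\le m_0(n)\le2\kappa n^{\gamma-1}\le\tfrac13\qquad\text{and}\qquad\lceil Dn^{1-\gamma}\rceil\le n .$$
Apply Lemma \ref{l.transfer} to $v=m_0\one_{[0,n_1)}$, with $I=[0,n_1)$ and $I'=[n_1,n_1+L)$. As $L\to\infty$ we have $\|\Pi v\|_\infty=O(1/L)$, whereas $m_0\gtrsim L^{\gamma-1}$ on $I'$. We may thus fix $L$ so that $|\Pi v|\le m_0/2$ on $I'$. The function $m=m_0-(v-\Pi v)$ vanishes on $[0,n_1)$, and
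\begin{equation}\label{e.m}
\tfrac14\kappa n^{\gamma-1}\le m(n)\le3\kappa n^{\gamma-1}\le\tfrac12\qquad(n\ge n_1).
\end{equation}
Since $v-\Pi v$ is balanced, the generating function of $m$ is $w^{-\gamma}P(w)+w^pP_1(w)$, where $w=1-z$ and $P_1$ is a polynomial. Consequently $M_i=m^{*i}*A^0$ has order $i\gamma$ for $0\le i\le k$. In $M_k$, the terms involving $P_1$ have order $\beta-p<0$. The choice of $P$ therefore gives
\begin{equation}\label{e.Mk}
M_k(n)=cn^\beta+O(1).
\end{equation}

\smallskip
\emph{The rounding.} Define consecutive intervals $I_j=[y_j,y_{j+1})$ by
$$y_1=n_1,\qquad \ell_j=\lceil Dy_j^{1-\gamma}\rceil,\qquad y_{j+1}=y_j+\ell_j .$$
Then $y_{j+1}\le2y_j$ and $p\le\ell_j\le\ell_{j+1}\le2\ell_j$. By \eqref{e.m} and the choice of $D$,
\begin{equation}\label{e.room}
m\ge\tfrac18\kappa y_j^{\gamma-1}\ge C_p/\ell_j\quad\text{on }I_j,\qquad\qquad\sum_{x\in I_j}m(x)\lesssim1 .
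\end{equation}
Let $\Pi_j$ be the map from Lemma \ref{l.transfer} for the pair $I_j,I_{j+1}$. Let $U_1,U_2,\dots$ be independent and uniform on $[0,1)$, and let $\mathcal F_j$ be generated by $U_1,\dots,U_j$.

Start with $\rho_0=0$. Suppose that $\rho_{j-1}$ is $\mathcal F_{j-1}$-measurable, supported in $I_j$, and bounded by $C_p/\ell_j$. By \eqref{e.m} and \eqref{e.room}, the function
$$\lambda_j=m\one_{I_j}-\rho_{j-1}$$
satisfies $0\le\lambda_j\le2m\le1$. We round it by systematic sampling \cite{Ma}. With $F_j(x)=\sum_{t\le x}\lambda_j(t)$, put
\begin{gather*}
\mu_j(x)=\lfloor F_j(x)+U_j\rfloor-\lfloor F_j(x-1)+U_j\rfloor,\\
v_j=\mu_j-\lambda_j,\qquad\rho_j=\Pi_jv_j,\qquad\nu_j=v_j-\rho_j .
\end{gather*}
The function $\mu_j$ is supported in $I_j$ and takes only the values $0$ and $1$. The partial sums of $v_j$ equal $\lfloor F_j(x)+U_j\rfloor-F_j(x)$, so they lie in $(-1,1)$. By Lemma \ref{l.transfer}, $|\rho_j|\le C_p/\ell_{j+1}$, and the construction can be continued for every outcome.

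Each $\nu_j$ is balanced and supported in $[y_j,y_j+3\ell_j]$. By \eqref{e.room},
$$\|\nu_j\|_1\le2\|\lambda_j\|_1+1+C_p\le B$$
for a constant $B$. Since $\EE\lfloor y+U_j\rfloor=y$ for every real $y$, we have $\EE[v_j\,|\,\mathcal F_{j-1}]=0$. As $\Pi_j$ is linear and deterministic, the same is true of $\nu_j$. Finally,
$$\mu:=\sum_j\mu_j=\sum_j\big(m\one_{I_j}-\rho_{j-1}+v_j\big)=m+\sum_j\nu_j ,$$
where all sums are locally finite. The function $\mu$ is the indicator of a set, and we let $a_1<a_2<\cdots$ be its elements. The estimate below shows in particular that this set is almost surely infinite.

\smallskip
\emph{The error.} Given a large $n$, let $J$ be the largest index with $y_J\le n$. We have $y_{j+1}^\gamma-y_j^\gamma\ge\gamma\ell_j(2y_j)^{\gamma-1}\gtrsim1$, and so
$$J\lesssim n^\gamma,\qquad\qquad\ell_J\lesssim n^{1-\gamma}.$$
The functions $\nu_j$ with $j>J$ vanish on $[0,n]$. Writing $S=\nu_1+\dots+\nu_J$, we obtain
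\begin{equation}\label{e.expand}
R_k(n)=\mu^{*k}*A^0(n)=M_k(n)+\sum_{r=1}^k\binom kr\,S^{*r}*M_{k-r}(n).
\end{equation}

Fix $r\in[1,k]$. We verify \eqref{e.H} for $M=M_{k-r}$, which has order $b=(k-r)\gamma$. For $1\le l\le k$, the function $\nu_j^{*l}$ is balanced, is supported in $[ly_j,\,ly_j+3l\ell_j]$, and has $\ell^1$ norm at most $B^l$. Given $x$, let $i\le J$ be the largest index with $ly_i\le x$. If there is none, the sum in \eqref{e.H} vanishes. Otherwise the terms with $j>i$ vanish, while $x-ly_j\ge l(i-j)\ell_j$ for $j\le i$. Lemma \ref{l.local} now gives
$$\sum_{j=1}^J\big|\nu_j^{*l}*M(x)\big|\lesssim\ell_J^{\,b}\sum_{j\le i}(1+i-j)^{-2}\lesssim n^{(k-r)\gamma(1-\gamma)} .$$
By Lemma \ref{l.chaos} and the Borel--Cantelli lemma, it is almost surely true that, for all large $n$ and all $1\le r\le k$,
\begin{equation}\label{e.terms}
\big|S^{*r}*M_{k-r}(n)\big|\lesssim\big(n^{\gamma/2}\sqrt{\log n}\,\big)^{r-1}\big(n^{\gamma(1-\gamma)}\big)^{k-r}.
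\end{equation}
The right-hand side is a product of $k-1$ factors. If $\gamma<1/2$, each of them is $O(n^{\gamma(1-\gamma)})$, and the product is $O(n^\theta)$. If $\gamma\ge1/2$, each is $O(n^{\gamma/2}\sqrt{\log n})$, and the product is $O(n^\theta(\log n)^{(k-1)/2})$. Together with \eqref{e.Mk} and \eqref{e.expand}, this proves the theorem.
\end{proof}

\section{Some corollaries for representation functions}\label{s.cor}

Theorem \ref{t.linear} is the case $\beta=1$, $k\ge3$ of Theorems \ref{t.lower} and \ref{t.upper}. For $\beta=1$ and $k=2$ we have $\theta=1/4$. Here Theorem \ref{t.lower} recovers \eqref{e.EF}, and Theorem \ref{t.upper} improves \eqref{e.Ru}.

\begin{corollary}\label{c.two}
For every $c>0$ there is a strictly increasing sequence with
$$R_2(n)=cn+O\big(n^{1/4}\sqrt{\log n}\,\big).$$
\end{corollary}

We can also answer Vaughan's question throughout the range $0<\beta<k$.

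\begin{corollary}\label{c.vaughan}
A sequence with $R_k(n)=cn^\beta+o\big(n^{\beta-3\beta/(2k)}\big)$ exists if and only if
$$k\ge3\qquad\text{and}\qquad\beta>\frac{k}{2(k-1)} .$$
\end{corollary}

\begin{proof}
By Theorems \ref{t.lower} and \ref{t.upper}, such a sequence exists exactly when $\theta<(k-\frac32)\gamma$. By \eqref{e.theta}, this means that both $\frac12(k-1)$ and $(k-1)(1-\gamma)$ are smaller than $k-\frac32$. The first condition is $k\ge3$, and the second is $(k-1)\gamma>\frac12$.
\end{proof}

\noindent\emph{Remark:} For $\beta<k/2$ the largest bound in \eqref{e.terms} is the one with $r=1$. It holds for every outcome, which is why no logarithm appears. For $\beta\ge k/2$ the term $r=k$ dominates, and a power of $\log n$ still separates our two bounds. In particular, we do not decide whether $R_2(n)=cn+O(n^{1/4})$ is possible.

\end{document}
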